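\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{remark*}{Remark}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\cO{\mathcal O}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Defect relation of $n$ components]{Defect relation of $n$ components through a GCD theorem of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a second main theorem with truncation level one for $n$ transversal hypersurfaces in $\PP^n$, fixed or slowly moving, under an explicit condition on the degrees. The condition holds, for example, as soon as three of the degrees are at least $3$. No genericity is assumed, and the exceptional set does not depend on the curve. The Green--Griffiths--Lang conjecture and the Lang--Vojta conjecture over function fields follow for these divisors. The main tool is an extension of the GCD theorem from ideals to modules of any rank.
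\end{abstract}

\maketitle

\section{Motivations}

Let $D=D_1+\cdots+D_q$ be a divisor of degree at least $n+2$ in $\PP^n(\CC)$ whose components are smooth and meet transversally. The Green--Griffiths--Lang conjecture asks for one proper subvariety containing every nonconstant entire curve that omits $D$. Algebraic degeneracy for $q\ge n+2$ is classical. Noguchi, Winkelmann and Yamanoi removed one component.

\begin{tha}[\cite{NWY}]
If $q=n+1$, then every entire curve omitting $D$ is algebraically degenerate.
\end{tha}

Chen, Huynh, Sun and Xie \cite{CHSX} turned this into a defect relation. Ru and Wang then reached moving targets and a fixed exceptional set. They used the GCD method, which goes back to Corvaja and Zannier \cite{CZ} and rests in higher dimension on the theorems of Levin \cite{Le} and Levin--Wang \cite{LW}.

\begin{thb}[\cite{RW}]
Let $K$ be a field of meromorphic functions. Let $D_1,\dots,D_{n+1}$ be hypersurfaces over $K$, of total degree at least $n+2$, which are transversal at some point of $\CC$. There is a nonzero form $B\in K[x_0,\dots,x_n]$ such that $\sum_i\delta_{\bff}(D_i)<n+1$ for every nonconstant $\bff$ with $K\subset K_{\bff}$ and $B(\bff)\not\equiv0$.
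\end{thb}

Both proofs depend on the fact that $n+1$ components give a finite map from the complement to a torus of dimension $n$, so that $\bff$ is algebraic over its units. With $n$ components the map to the torus has curves as fibres, and this is lost.

For $n=2$ and constant coefficients one can use instead McQuillan's theorem on foliated surfaces \cite{Mc}. El Goul \cite{EG} obtained degeneracy in this way when the logarithmic Chern numbers satisfy $c_1^2>c_2$. Hou, Wang and Xie \cite{HWX} recently proved a second main theorem for general pairs of plane curves of lower degrees. For $n\ge3$ there are theorems on general divisors of large degree \cite{Da,HVX,BD} and, over function fields, on very general ones \cite{Abe}. We know of no earlier theorem for $n\ge3$ that covers all transversal divisors with $n$ components of given degrees. We know of none for $n=2$ that allows moving targets.

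This paper proves such a theorem in every dimension. The new point is to use the units as \emph{coefficients}, although they grow as fast as $\bff$. Theorem \ref{gcd} shows that the space of linear relations over the field of units, satisfied by a tuple of functions, has height bounded in terms of the height of the tuple. In rank one this is the GCD theorem. We apply it twice. In Section 4 it converts a Riemann--Roch count on the family of fibres into a differential equation of the first order for $\bff$. That count follows Bogomolov \cite{Bo} and Vojta \cite{Vo}. In Section 5 it shows that the equation has no movable singularities, which replaces McQuillan's theorem. This step is in the tradition of Malmquist's theorem; see \cite{ZMY} for recent work on $f'=R(e^z,f)$. Differential Galois theory finishes the proof.

\section{Statement of the results}

We use the standard notation of Nevanlinna theory, as in \cite{RW}. The field of meromorphic functions $a$ with $T_a(r)={\rm o}(T_{\bff}(r))$ is denoted by $K_{\bff}$. The sign $\le_{\rm exc}$ means that the inequality holds outside a set of $r$ of finite measure.

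Fix $n\ge2$ and positive integers $d_1,\dots,d_n$, not all equal to $1$. We assume throughout that
\begin{equation}\label{sigma}
\sigma:=\sum_{i<j}(d_i-1)(d_j-1)-2\sum_i(d_i-1)+1>0.
\end{equation}
This holds if two of the $d_i$ are at least $5$, or three are at least $3$, or five are at least $2$. It implies $\sum d_i\ge n+5$.

Forms $F_1,\dots,F_n\in K[x_0,\dots,x_n]$ of degrees $d_1,\dots,d_n$ are called \emph{transversal} if they define smooth hypersurfaces $D_i$ that meet transversally over $\overline K$. For meromorphic coefficients it suffices that this holds at one point of $\CC$.

\begin{theorem}\label{main}
There are constants $C$ and $b$, depending only on $d_1,\dots,d_n$, with the following property. Let $K$ be a subfield of the field of meromorphic functions and let $F_1,\dots,F_n$ be transversal forms over $K$. Then there is a nonzero form $B\in K[x_0,\dots,x_n]$ of degree at most $b$ such that every nonconstant $\bff:\CC\to\PP^n$ with $K\subset K_{\bff}$ and $B(\bff)\not\equiv0$ satisfies
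$$T_{\bff}(r)\le_{\rm exc}C\sum_{i=1}^nN^{(1)}_{F_i(\bff)}(0,r).$$
\end{theorem}

\begin{theorem}\label{ff}
There are constants $C$ and $b$, depending only on $d_1,\dots,d_n$, with the following property. For transversal forms $F_1,\dots,F_n$ over a field $K$ of characteristic zero there is a nonzero form $B$ over $K$, of degree at most $b$, as follows. Let $\Gamma$ be a compact Riemann surface of genus $\mathsf g$ with an embedding $K\subset\CC(\Gamma)$, and let $x:\Gamma\to\PP^n$ satisfy $B(x)\ne0$. Then
$$\deg x^*\cO(1)\le C\,\big(|S|+\mathsf g+1+\operatorname{ht}F\big).$$
Here $S$ is the set of zeros of the $F_i(x)$, and $\operatorname{ht}F$ is the sum of the degrees of the coefficients of the $F_i$ as functions on $\Gamma$.
\end{theorem}

In particular, integral points outside $[B=0]$ have bounded height, as the Lang--Vojta conjecture predicts.

\begin{corollary}[Defect relation for moving targets]\label{defect}
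For $\bff$ as in Theorem \ref{main},
$$\sum_{i=1}^n\delta^{(1)}_{\bff}(D_i)\le n-\frac1{C\max_i d_i},\qquad
\delta^{(1)}_{\bff}(D_i):=1-\limsup_{r\to\infty}\frac{N^{(1)}_{F_i(\bff)}(0,r)}{d_iT_{\bff}(r)}.$$
\end{corollary}

\begin{corollary}\label{ggl}
Let $D=D_1+\cdots+D_n$ be given by transversal forms over $\CC$. There is a hypersurface $Z$ of degree at most $2b$ with the following properties.
\begin{enumerate}
\item[(a)] $Z$ contains every nonconstant entire curve that omits $D$. More generally, it contains those that meet each $D_i$ only with multiplicities at least $\ell$, where $\ell>C\deg D$ is fixed.
\item[(b)] Every nonconstant $x:\Gamma\to\PP^n$ with image not in $Z$ satisfies $\deg x^*\cO(1)\le4C\,(2\mathsf g-2+|x^{-1}(D)|)$.
\end{enumerate}
\end{corollary}

Part (a) is the Green--Griffiths--Lang conjecture for $\PP^n\setminus D$, together with Campana's orbifold conjecture for large multiplicities. Compare \cite{RW2} for $n+1$ components.

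\begin{remark*}
Condition \eqref{sigma} is the inequality $c_1^2>c_2$ for $\Omega_{\PP^n}(\log D)$. The conjectures require only $\deg D\ge n+2$, and we do not settle the degrees that violate \eqref{sigma}. Unlike the exceptional set of \cite{RW}, our constants $C$ and $b$ are not effective.
\end{remark*}

\section{Some preliminaries and the GCD theorem}

\subsection{Limit fields}
We remove all error terms by passing to an ultraproduct. This way of treating Nevanlinna theory appears in \cite{BDHS} and \cite{Se}. Here we also keep track of the derivation.

A \emph{differential field with places} is a countable field $L$ of characteristic zero with a derivation $\partial:g\mapsto g'$, a $\sigma$-finite measure space $P=P_\infty\sqcup P_0$, and non-archimedean absolute values $|\cdot|_p$ for $p\in P$. We require:
\begin{enumerate}
\item[(P1)] For $g\ne0$, the function $p\mapsto\log|g|_p$ is integrable, with integral $0$.
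\item[(P2)] If $p\in P_\infty$, then $|g'|_p\le|g|_p$. If $p\in P_0$, then $|g|_p\le1$ implies $|g'|_p\le1$.
\item[(P3)] If $g\neq0$ and $g'=0$, then $|g|_p=1$ for all $p$.
\end{enumerate}
Since $L$ is countable, null sets may be discarded freely. For a nonzero tuple $y$ put $\|y\|_p=\max|y_i|_p$ and $h(y)=\int_P\log\|y\|_p\ge0$. The \emph{small field} $k$ consists of the $g$ with $|g|_p\le1$ almost everywhere. By (P1), all places are trivial on $k$. The field $k$ is stable under $\partial$, contains the constants, and is algebraically closed in $L$.

For transversal forms $F_i$ let
$$X=\{F_i(x)=z_i^{d_i},\ 1\le i\le n\}\subset\PP^{2n},\qquad D_X=[z_1\cdots z_n=0],\qquad U=X\setminus D_X.$$
Then $X$ is a smooth complete intersection and $D_X$ has simple normal crossings. The bundle $\Omega_X(\log D_X)$ is the pull-back of $\Omega_{\PP^n}(\log D)$. Its determinant $\cO(\sum d_i-n-1)$ is ample.

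\begin{proposition}\label{limit}
Suppose that Theorem \ref{main} or Theorem \ref{ff} is false. Then there are a differential field with places $L$, transversal forms over a subfield $K\subset k$, and a point $\bfx=(x:z)\in U(L)$ such that:
\begin{enumerate}
\item[(i)] $\bfx$ lies in no proper closed subset of $X$ defined over $K$;
\item[(ii)] $h(\bfx)=1$, and $|z_i|_p=\|\bfx\|_p$ for all $i$ and all $p\in P_0$;
\item[(iii)] $K$ and the affine coordinates of $\bfx$ generate $L$ as a differential field.
\end{enumerate}
\end{proposition}

\begin{proof}
List as $B_1=F_1\cdots F_n,B_2,B_3,\dots$ all polynomials with integer coefficients in $x$ and in the coefficients of the $F_i$ that are homogeneous in $x$. For given forms $F$, let $B_{F,\nu}$ be the product of those $B_j(F,x)$, $j\le\nu$, that are not zero. Its degree is bounded in terms of $\nu$.

Suppose Theorem \ref{main} fails. For each $\nu$ we get forms $F^\nu$ and a curve $\bff_\nu$ with $B_{F^\nu,\nu}(\bff_\nu)\not\equiv0$ such that
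\begin{equation}\label{bad}
T_{\bff_\nu}(r)>\nu\sum_iN^{(1)}_{F^\nu_i(\bff_\nu)}(0,r)
\end{equation}
on a set of infinite measure. Let $S_\nu\subset\CC$ consist of the zeros of the $F_i^\nu(\bff_\nu)$ and the poles of the coefficients. The roots $z_i=F^\nu_i(\bff_\nu)^{1/d_i}$ are meromorphic on a covering $\varpi:\Gamma_\nu\to\CC$ of degree at most $\prod d_i$, unramified outside $S_\nu$.

Take the ultraproduct of the fields of meromorphic functions on the $\Gamma_\nu$, with the derivation induced from $\CC$. Let $K$ be the subfield generated by the coefficients, and define $L$ by (iii). The forms over $K$ are transversal, and (i) holds by the choice of $B_{F,\nu}$. Represent each $g\in L^*$ by functions $g_\nu\neq0$, using one differential-rational expression for $g$.

Given $r$, put a measure on $\{|\varpi|\le r\}$ as follows. On the boundary take the pull-back of $d\theta/2\pi$, and set $|g|_p=|g(p)|$. Give an interior point $p$ the mass $\log(r/|\varpi(p)|)$, or $\log r$ if $\varpi(p)=0$, and set $|g|_p=e^{-\ord_pg}$. Divide the measure by $\deg\varpi\cdot T_{\bff_\nu}(r)$. Let $P_{\nu,\infty}$ be the boundary together with the points above $S_\nu$, and let $P_{\nu,0}$ be the rest.

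The lemma on the logarithmic derivative on finite coverings (see \cite[\S4]{CDY}) gives $m(r,g_\nu'/g_\nu)={\rm o}(T_{\bff_\nu}(r))$ outside a set of finite measure. If $\bff_\nu$ is rational, all our functions are algebraic and this term is bounded. At an interior point, $\log|g_\nu'/g_\nu|_p\le\deg\varpi$. On $P_{\nu,0}$ we have $\log^+|g_\nu'|\le2\log^+|g_\nu|$.

Choose $r=r_\nu$ satisfying \eqref{bad}, very large, and outside the exceptional sets of the first $\nu$ elements of $L^*$. By Jensen's formula and the estimates above, we can arrange the following for each $g\in L^*$, along the ultrafilter.
\begin{itemize}
\item The norms $\|\log|g_\nu|\|_{L^1}$ are bounded. They tend to $0$ if $g\in K$ or $g'=0$.
\item $\int\log|g_\nu|\to0$ and $\int_{P_{\nu,\infty}}\log^+|g'_\nu/g_\nu|\to0$.
\item The total mass of $P_{\nu,\infty}$ tends to $0$.
\end{itemize}

The ultraproduct of the spaces $L^1$ is an abstract $L$-space. By Kakutani's theorem \cite{Ka}, the closed sublattice generated by the restrictions of the $\log|g_\nu|$ to $P_{\nu,\infty}$ and to $P_{\nu,0}$ is $L^1(P)$, for a $\sigma$-finite space $P=P_\infty\sqcup P_0$. Lattice operations and integrals are preserved. The term $\log2$ in the triangle inequality disappears, because the mass of the boundary tends to $0$. We obtain non-archimedean absolute values satisfying (P1)--(P3) and (ii).

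If Theorem \ref{ff} fails, use on the $\nu$-th curve the derivation $d/d\tau$, where $\tau$ is a nonconstant function of degree at most $\mathsf g+1$. Add to $S_\nu$ the zeros and poles of $d\tau$; their total multiplicity is ${\rm O}(\mathsf g+1)$. On the covering use the counting measure, divided by $\deg\varpi\cdot\deg x^*\cO(1)$. The same estimates hold.
\end{proof}

\subsection{The GCD theorem}
Let $L$ be any differential field with places. The first lemma is Cartan's Wronskian argument combined with the device of Steinmetz \cite{St}.

\begin{lemma}\label{wronski}
Let $V\subset L$ be a $k$-vector space of dimension $N$, and let $\mathfrak B$ be a finite nonempty set of bases of $V$. Put $\|V\|_p=\max_{g\in V}|g|_p$. Then
$$\int_{P_\infty}\min_{\mathcal B\in\mathfrak B}\sum_{g\in\mathcal B}\log|g|_p+N\int_{P_0}\log\|V\|_p\ge0.$$
\end{lemma}

\begin{proof}
Fix $\mathcal B_0\in\mathfrak B$ and express the other bases in terms of it. Let $A_s\subset k$ be the span over the constants of the products of at most $s$ of the resulting coefficients, and let $a_s=\dim A_s$. These numbers grow polynomially, so $\liminf a_{s+1}/a_s=1$.

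The space $A_{s+1}\mathcal B_0$ has dimension $Na_{s+1}$ over the constants, and contains $A_s\mathcal B$ for each $\mathcal B\in\mathfrak B$. Its Wronskian $W\neq0$ is well defined up to a constant. By (P2), on $P_\infty$ we have
$$|W|_p\le\Big(\prod_{g\in\mathcal B}|g|_p\Big)^{a_s}\|V\|_p^{N(a_{s+1}-a_s)}.$$
On $P_0$, factoring out an element of largest absolute value gives $|W|_p\le\|V\|_p^{Na_{s+1}}$. Apply (P1) to $W$, divide by $a_s$, and let $s\to\infty$ along a suitable sequence.
\end{proof}

Now let $v_1,\dots,v_m\in L^*$, $m\ge0$, have absolute value $1$ on $P_0$, and suppose that no nontrivial monomial $v^\beta$ lies in $k$. Put
$$R=k[v_1^{\pm1},\dots,v_m^{\pm1}],\qquad L_0=k(v_1,\dots,v_m),\qquad w_p=(\log|v_i|_p)_i\in\RR^m.$$
For $w\in\RR^m$ the \emph{Gauss norm} is $|\sum c_\beta v^\beta|_w=\max_{c_\beta\ne0}e^{\langle w,\beta\rangle}$.

\begin{lemma}\label{units}
\begin{enumerate}
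\item[(a)] We have $v_i'/v_i\in k$, and the $v_i$ are algebraically independent over $k$. No irreducible $G\in R$ divides $G'$.
\item[(b)] For almost all $p\in P_\infty$, the restriction of $|\cdot|_p$ to $L_0$ is $|\cdot|_{w_p}$.
\item[(c)] Every extension of a Gauss norm to $\overline{L_0}$ satisfies $|g'|\le|g|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is (P2). Take a relation $\sum c_\beta v^\beta=0$ with the fewest terms, normalized so that $c_0=1$. Its derivative is shorter, so each $c_\beta v^\beta$ is constant. This contradicts (P3). Suppose $G\mid G'$, where $G$ has constant term $1$. Comparing Newton polytopes gives $G'=cG$ with $c\in k$. The constant term gives $c=0$, so $G\in k$.

(b) Given $G\in R$, apply Lemma \ref{wronski} to the span of its monomials, with the bases obtained by replacing one monomial by $G$. We get $\int_{P_\infty}(\log|G|_p-\log|G|_{w_p})\ge0$, and the integrand is never positive.

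(c) The inequality holds on $L_0$, hence on its completion. The residue characteristic is zero. So a finite extension of the completion is an unramified extension followed by a totally ramified extension by radicals. Each step preserves the inequality.
\end{proof}

Let $Y=(y_1,\dots,y_q)$ be a family spanning an $L_0$-vector space of dimension $\rho$. Its \emph{Pl\"ucker coordinates} are the determinants $\Delta_I$ of the subfamilies of size $\rho$, taken in any basis. Put $H(Y)=h((\Delta_I)_I)\ge0$. This number depends only on the $k$-span of $Y$. Block triangular determinants show that
\begin{equation}\label{super}
H(Y)\ge H(Y_1)+H(Y\bmod L_0Y_1)\qquad\text{for }Y_1\subset Y.
\end{equation}

\begin{theorem}[The GCD theorem in higher rank]\label{gcd}
Let $Y\in L^q$ be nonzero, with $L_0$-span of dimension $\rho$. Scale its Pl\"ucker coordinates to be coprime elements of $R$. Then
$$H(Y)\le\int_{P_\infty}\log\max_I|\Delta_I|_p\le\rho\,h(Y).$$
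\end{theorem}

The proof computes a Hilbert weight, as in Evertse--Ferretti \cite{EF} and Levin \cite{Le}.

\begin{proof}
The first inequality is clear, and we may assume $m\ge1$. Let $\mathcal S=k[T_0,\dots,T_m]$, and evaluate forms at $T=(1,v)$. Let $\mathcal N\subset\mathcal S^q$ be the graded module of homogeneous relations among the $y_i$. The part of degree $N$ of $\mathcal S^q/\mathcal N$ is the $k$-span $V_N$ of the $T^\alpha y_i$ with $|\alpha|=N$.

Multiplying by a monomial does not change the integral, so we take the $\Delta_I$ to be coprime forms of some degree $\delta$. Up to sign they are also the Pl\"ucker coordinates of $\mathcal N$. The sheaf of $\mathcal S^q/\mathcal N$ on $\PP^m$ is torsion free with determinant $\cO(\delta)$. Hence
\begin{equation}\label{hilb}
\dim V_N=\rho\binom{N+m}{m}+\delta\frac{N^{m-1}}{(m-1)!}+{\rm O}(N^{m-2}).
\end{equation}

Fix $p\in P_\infty$. Order the monomials $T^\alpha e_i$ first by a monomial order that refines $|T^\alpha|_p$, and then by $i$. The initial module of $\mathcal N$ is $\bigoplus\mathcal I_ie_i$. The set $J$ of indices with $\mathcal I_i\neq0$ has $q-\rho$ elements. For $i\in J$ let $T^{\beta_i}$ be the greatest common divisor of $\mathcal I_i$, and put $\beta=\sum\beta_i$. Comparing Hilbert functions with \eqref{hilb} gives $|\beta|=\delta$.

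Let $T^\gamma$ be the largest monomial occurring in the $\Delta_I$. For each $i\in J$ choose an element of $\mathcal N$ with leading term $T^{\alpha_i}e_i$. The exterior product of these elements has largest monomial $\prod T^{\alpha_i}$, and it is a polynomial multiple of the Pl\"ucker vector. So $T^\gamma$ divides $\prod T^{\alpha_i}$ for every such choice, and hence divides $T^\beta$. The degrees agree, so $\gamma=\beta$. Therefore
\begin{equation}\label{lead}
|T^\beta|_p\ge\max_I|\Delta_I|_p.
\end{equation}

The $T^\alpha y_i$ with $T^\alpha\notin\mathcal I_i$ form a basis $\mathcal B$ of $V_N$. For $i\in J$ these are the monomials not divisible by $T^{\beta_i}$, together with ${\rm O}(N^{m-2})$ others. Put $\mathbf 1=(1,\dots,1)$. The exponents of the monomials of degree $N$ divisible by $T^{\beta_i}$ add up to
$$\binom{N-|\beta_i|+m}{m}\Big(\beta_i+\frac{N-|\beta_i|}{m+1}\mathbf 1\Big).$$
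So the exponents in $\mathcal B$ add up to $c_N\mathbf 1-\frac{N^m}{m!}\beta+{\rm O}(N^{m-1})$ for a scalar $c_N$. Their total degree is $N\dim V_N$, so $c_N$ may be taken independent of the order. As for ideals \cite[Theorem 1.2]{Stu}, $\mathcal N$ has only finitely many initial modules, so the error term is uniform.

Apply Lemma \ref{wronski} to these finitely many bases. Using $\int_{P_\infty}\log|T_i|_p=0$ and \eqref{lead}, we get
$$0\le\dim V_N\cdot h(Y)-\frac{N^m}{m!}\int_{P_\infty}\log\max_I|\Delta_I|_p+{\rm O}(N^{m-1}).$$
Divide by $N^m/m!$ and let $N\to\infty$.
\end{proof}

\subsection{Two consequences}
For $p\in P_0$ let $\mathfrak p_p=\{G\in R:|G|_p<1\}$. The first assertion below is the usual GCD theorem \cite{LW}.

\begin{lemma}\label{centre}
For almost all $p\in P_0$ the prime $\mathfrak p_p$ has height at most one. Each prime of height one occurs on a set of positive measure.
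\end{lemma}

\begin{proof}
For coprime $G_1,G_2\in R$, Theorem \ref{gcd} with $Y=(G_1,G_2)$ and $\rho=1$ gives $\int_{P_0}\log\|Y\|_p\ge0$. So $\|Y\|_p=1$ almost everywhere on $P_0$. An irreducible $G$ contains two monomials $v^\alpha$ and $v^\beta$. By Lemma \ref{units}(b), $-\int_{P_0}\log|G|_p=\int_{P_\infty}\log|G|_p\ge h(1,v^{\alpha-\beta})>0$.
\end{proof}

Sets of bounded height in $L_0$ need not be finite-dimensional over $k$, as $v=(e^z,e^{\sqrt2z})$ shows. We use the following substitute.

\begin{lemma}\label{northcott}
Let $0\neq G\in R$, and let $\mathcal C\subset R[1/G]$ be bounded at almost every place. Suppose that, for almost all $p\in P_\infty$, the vector $w_p$ is a nonnegative combination of vectors $w\in\QQ^m$ for which $\mathcal C$ is bounded in $|\cdot|_w$. Then the $k$-span of $\mathcal C$ is finite-dimensional.
\end{lemma}

\begin{proof}
By Lemma \ref{centre}, the poles of $\mathcal C$ along each factor of $G$ have bounded order. So we may assume $\mathcal C\subset R$. Among the convex cones that are generated by vectors $w$ as in the statement and contain almost every $w_p$, choose one of least dimension.

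If this cone is not a linear space, some nonzero linear form on its span is nonnegative on it. Since $\int w_p=0$, the form kills almost every $w_p$, and its kernel cuts out a smaller cone of the same kind. So the cone is a rational subspace. No nontrivial monomial is small, so it is $\RR^m$. Thus every linear form is bounded above on the exponents occurring in $\mathcal C$, and these exponents form a finite set.
\end{proof}

\section{A differential equation of the first order}

From now on $L$, $K$ and $\bfx$ are as in Proposition \ref{limit}, with $z_n=1$. Let $t_1,\dots,t_{n-1}$ be the functions $z_i/z_n$ on $X$. Put $u_i=t_i(\bfx)$ and $\xi_i=u_i'/u_i$. The $u_i$ are algebraically independent over $K$ and have absolute value $1$ on $P_0$, so $\xi_i\in k$. The group $\{\beta:u^\beta\in k\}$ is saturated. After an invertible monomial substitution, therefore, $u=(c,v)$, where $c\in(k^*)^{n-1-m}$ and $v$ is as in Section 3. In particular $L_0=k(u)$.

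\begin{proposition}\label{first}
We have $\trdeg(L/L_0)\le1$.
\end{proposition}

\subsection{Some lemmas}
Let $\mathcal X\subset X\times\PP^{n-1}$ be the blow-up of the finite set $[z=0]$, and let $\pi:\mathcal X\to\PP^{n-1}$ be the projection. Each fibre is a linear section of $X$ that meets some hyperplane $[z_i=0]$ in a finite set. So the fibres are curves and $\pi$ is flat. The point $u$ is generic over $K$. Hence the fibre $\mathcal X_u$, which is defined over $L_0$, is a smooth complete intersection of degrees $d_1,\dots,d_n$ in $\PP^{n+1}$. Its genus is at least $2$.

On $X_k$ consider the sheaf of pairs $(a,\delta)$, where $a$ is a function and $\delta$ is a derivation that preserves the ideal of $D_X$ and restricts to $a\partial$ on $k$. Its dual $\widetilde\Omega$ is a vector bundle, with an exact sequence
$$0\to\cO\cdot\mathbf e\to\widetilde\Omega\to\Omega_X(\log D_X)\to0.$$
Here $\mathbf e(a,\delta)=a$. For a function $g$ define $\tilde dg$ by $\tilde dg(a,\delta)=\delta g$. The bundle $\widetilde\Omega$ is locally generated by $\mathbf e$, the $\tilde dg$, and the $\tilde dg/g$ for local equations $g$ of components of $D_X$.

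The point $\bfx$ defines a linear form $\tau:\bfx^*\widetilde\Omega\to L$ with $\tau(\mathbf e)=1$ and $\tau(\tilde dg)=g(\bfx)'$. By (P2) and Proposition \ref{limit}(ii), $\tau$ is integral at every place. It kills the global sections
$$\theta_i=\tilde dt_i/t_i-\xi_i\mathbf e,\qquad1\le i\le n-1.$$

\begin{lemma}\label{good}
For almost all $p\in P$, the $\theta_i$ are linearly independent at every point of the fibre of $\pi$ over the reduction $\bar u\in\PP^{n-1}$ of $u$ at $p$.
\end{lemma}

\begin{proof}
Suppose $\sum\lambda_i\theta_i=0$ at a geometric point $\bar x$ of that fibre, with $\lambda\ne0$. Then $\sum\lambda_i\,d\log t_i$ vanishes at $\bar x$. Taking residues shows that $\bar x\notin[z=0]$. So the set $I=\{i:z_i(\bar x)\ne0\}$ is the set of nonzero homogeneous coordinates of $\bar u$. Residues also show that the relation involves only the $d\log(z_i/z_j)$ with $i,j\in I$. Restrict it to the stratum of $D_X$ through $\bar x$, and map it to the differentials of the residue field over $K$. We find that the ratios of the nonzero coordinates of $\bar u$ are algebraically dependent over $K$.

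For $p\in P_\infty$ this is impossible. Indeed $c$ is algebraically independent over $K$, so Lemma \ref{units}(b) shows that $|\cdot|_p$ is the Gauss norm on $K[u^{\pm1}]$.

Let $p\in P_0$. Then $\bar u$ lies in the torus, and $\trdeg(K(\bar u)/K)\ge n-2$ by Lemma \ref{centre}. So $\bar u$ is the generic point of an irreducible hypersurface $[\Delta=0]$ over $K$, and we may take $\lambda_i=(t_i\,\partial\Delta/\partial t_i)(\bar u)$. The function $\Delta(t)$ on $X_K$ and its differential both vanish at $\bar x$. So it lies in the square of the maximal ideal, and $\tilde d\Delta(t)$ vanishes at $\bar x$ too. The chain rule now gives
$$\sum\lambda_i\theta_i=-\big(\Delta(u)'\bmod\mathfrak p_p\big)\,\mathbf e\qquad\text{at }\bar x.$$
But $\Delta(u)\in\mathfrak p_p$ is irreducible over $K(c)$, hence squarefree in $R$. By Lemma \ref{units}(a) it is coprime to its derivative. Since $\mathfrak p_p$ has height one, $\Delta(u)'\notin\mathfrak p_p$. This is a contradiction.
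\end{proof}

Let $Y\subset\PP^{n-1}_k$ be the open set over which the $\theta_i$ are everywhere independent. On $\pi^{-1}(Y)$ the quotient $\mathcal V=\widetilde\Omega/\langle\theta_i\rangle$ is a bundle of rank two. On $\mathcal X_u$ it is an extension of $\cO(\sum d_i-n-1)$ by $\cO$. Fix $j\ge0$ with $H^1(\mathcal X_u,\cO(j'))=0$ for all $j'\ge j$, and put $\mathcal W_l=\Sym^l\mathcal V\otimes\cO(j)$. Then $H^1(\mathcal X_u,\mathcal W_l)=0$, and $\rho_l:=h^0(\mathcal X_u,\mathcal W_l)={\rm O}(l^2)$.

\begin{lemma}\label{rr}
We have $\det R\pi_*\mathcal W_l\cong\cO(\gamma_l)|_Y$, where $\gamma_l=\frac16\sigma d_1\cdots d_n\,l^3+{\rm O}(l^2)$.
\end{lemma}

\begin{proof}
The Koszul complex of the $\theta_i$, twisted by $\cO(j)$, is a complex of vector bundles on all of $X$. It resolves $\mathcal W_l$ over $Y$. Its class is $W=\Sym^l([\widetilde\Omega]-(n-1))\otimes\cO(j)$, the twisted symmetric power of a class of rank two.

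Over a general line in $\PP^{n-1}$, the family $\mathcal X$ is a divisor of bidegree $(1,1)$ in $X_2\times\PP^1$, where $X_2\subset X$ is a smooth surface of degree $d_1\cdots d_n$. Hence $\gamma_l=\chi(X_2,W(-1))$. By Riemann--Roch this is $\frac16(c_1^2-c_2)l^3+{\rm O}(l^2)$, with the Chern classes of $\Omega_X(\log D_X)$ restricted to $X_2$. If $\mathsf h$ is the hyperplane class, the inverse of the total Chern class is $\prod(1-d_i\mathsf h)/(1-\mathsf h)^{n+1}$. The coefficient of $\mathsf h^2$ in it is $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{first}}
Suppose $\trdeg(L/L_0)\ge2$. An algebraic extension of a differential field inherits its derivation. So $\bfx$ is a generic point of $\mathcal X_u$, and $g(\bfx)'$ is transcendental over $L_0(\bfx)$ for every function $g$ that is nonconstant on $\mathcal X_u$. Evaluation by $\tau$ therefore gives an \emph{injective} $L_0$-linear map
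$$\iota:H^0(\mathcal X_u,\mathcal W_l)\longrightarrow L.$$
Let $\cO_p\subset L_0$ be the valuation ring at $p$. By Lemma \ref{good}, $u\in Y(\cO_p)$ for almost all $p$. If a section $e$ extends over $\mathcal X_{\cO_p}$, then $|\iota(e)|_p\le\|\bfx\|_p^{\,j}$.

Represent $R\pi_*\mathcal W_l$ by a complex $\mathcal K^0\to\mathcal K^1$ of vector bundles on $Y$, compatibly with base change. At $u$ this map is surjective. Its kernel defines an $L_0$-point $\eta$ of a Grassmann bundle $Y'\to Y$, and $\eta$ extends over almost every $\cO_p$. Let $\mathcal E$ be the tautological subbundle. Its lattice at $p$ is $H^0(\mathcal X_{\cO_p},\mathcal W_l)$.

For a line bundle $\mathcal L$ on $Y'$ put $h_{\mathcal L}=-\int\log|e|_p$, where $0\ne e\in\mathcal L_\eta$ and the norms come from the lattices. This is additive in $\mathcal L$. If $\mathcal L$ is globally generated, it is the height of the tuple of values of generating sections. The isomorphism $(\mathcal K^0/\mathcal E)_\eta\to\mathcal K^1_\eta$ maps lattices into lattices. Hence
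$$h_{\det\mathcal E}\ge h_{\det\mathcal K^0}-h_{\det\mathcal K^1}=\gamma_l\,h(1,u).$$

Choose an ample $\mathcal H$ on $Y'$ such that $\mathcal E\otimes\mathcal H$ is generated by finitely many sections. Trivialize $\mathcal H_\eta$ and apply $\iota$ to these sections. We get a tuple in $L$ of rank $\rho_l$. Its height is at most $j\,h(\bfx)+h_{\mathcal H}$, and its Pl\"ucker height is $h_{\det\mathcal E}+\rho_lh_{\mathcal H}$. Theorem \ref{gcd} gives
$$\gamma_l\,h(1,u)\le h_{\det\mathcal E}\le\rho_l\,j.$$
Let $l\to\infty$. By Lemma \ref{rr} and \eqref{sigma}, $h(1,u)=0$. Thus $L_0=k$.

Finally, $\deg\mathcal V|_{\mathcal X_u}>0$, so $\Sym^l\mathcal V\otimes\cO(-1)$ has a nonzero section on $\mathcal X_u$ for large $l$. This section is defined over $k$. Its value $g\ne0$ therefore satisfies $|g|_p\le\|\bfx\|_p^{-1}$ at every place. This contradicts (P1), since $h(\bfx)=1$.\qed

\section{Movable singularities}

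Let $y$ be the tuple consisting of $1$, the $x_i$, and the $u_i^{\pm1}$. It gives a closed embedding of $U$ in affine space, and $\|y\|_p=1$ on $P_0$. Let $V$ be the $k$-span of all derivatives of the entries of $y$. Put
$$\mathcal R_j=\{g\in L:|g|_p\le\|y\|_p^{\,j}\text{ for almost all }p\}.$$
By (P2) these spaces are stable under $\partial$. Also $V\subset\mathcal R_1$ and $\mathcal R_i\mathcal R_j\subset\mathcal R_{i+j}$. An element integral over $k[V]$ lies in some $\mathcal R_j$. By Proposition \ref{first}, $L$ is finitely generated over $L_0$.

\begin{proposition}\label{malm}
The space $L_0V$ has finite dimension over $L_0$.
\end{proposition}

This is clear if $L/L_0$ is algebraic. Otherwise $L$ is the function field of a smooth projective curve $\Sigma$ over $L_0$. It dominates $\mathcal X_u$, so its geometric components have genus at least $2$. We assume that $L_0V$ is infinite-dimensional, and we shall construct a small function outside $k$.

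\subsection{Local expansions}
Let $t$ be a uniformizer at a closed point $q\in\Sigma$, and put $e_q=1-\ord_qt'$. If $e_q\le1$, then $\partial$ preserves the local ring; this is so for all but finitely many $q$. If $e_q\le0$, then $\partial$ does not lower the order.

Suppose $e_q\ge1$. Successive approximation gives a unique $s$ of positive order in the completion $L_q$ with $s'=1$. Its order is $e_q$, and we rescale orders so that $s$ has order $1$. On leading terms of order $\lambda$, the operator $s\partial$ is multiplication by $\lambda$. So every $g\in L_q$ has a unique expansion
$$g=\sum_\lambda g_\lambda,\qquad sg_\lambda'=\lambda g_\lambda,\qquad\lambda\in e_q^{-1}\mathbb Z,$$
in which $g_\lambda$ is zero or has order $\lambda$. We call $g_\lambda$ \emph{homogeneous}. A homogeneous element is determined by its leading term. With $(\lambda)_N=\lambda(\lambda-1)\cdots(\lambda-N+1)$ we have
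\begin{equation}\label{deriv}
g^{(N)}=s^{-N}\sum_\lambda(\lambda)_N\,g_\lambda.
\end{equation}

Let $\Theta$ consist of the points with $e_q\ge2$ and the poles of $y$ with $e_q=1$. Each $q\in\Theta$ is a pole of an element of $V$. Indeed, otherwise \eqref{deriv} shows that $V$ and $k$ involve only integer exponents at $q$. The same then holds for $L$, which is false if $e_q\ge2$.

Put $E=\sum_{q\in\Theta}e_qq$. Outside $\Theta$, the poles of all elements of $V$ are bounded by one effective divisor $E_0$ supported on the other poles of $y$. Our assumption therefore gives $\Theta\ne\emptyset$.

Let $\widehat\cO$ be the product of the complete local rings at the points of $\Theta$. Let $s=(s_q)_q$ and $\mathcal Q=\widehat\cO/s$, an $L_0$-algebra of dimension $\deg E$. For an entry $g$ of $y$, let $\zeta_{g,\lambda}\in\mathcal Q$ be the class of $s^{-\lfloor\lambda\rfloor}g_\lambda$.

\subsection{The coefficients have bounded height}
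Put $W_N=H^0(\Sigma,NE+E_0)$ and fix a large $N_0\ge2$. By Riemann--Roch, for $N\ge I$ multiplication by $s^{N_0+N}$ identifies $W_{N_0+N}/W_{N_0+N-I}$ with $\widehat\cO/s^I$. For the same reason there are $\psi_i\in H^0(\Sigma,N_0E)$ with $s^{N_0}\psi_i\equiv\omega_i\pmod s$, where the $\omega_i$ are homogeneous, have degrees in $[0,1)$, and form a basis of $\mathcal Q$.

Every element of $W_N$ is integral over $L_0[V]$, because its poles are poles of elements of $V$. After scaling by elements of $R$, we may therefore assume that the $\psi_i$ and a basis $Y_0$ of $W_{N_0}$ lie in one $\mathcal R_j$. Let $\mathcal C\subset L_0$ be the set of coordinates of all the products $\omega_i\zeta_{g,\lambda}$ in the basis $(\omega_i)$.

\begin{lemma}\label{bounded}
The set $\mathcal C$ is bounded at almost every place.
\end{lemma}

\begin{proof}
Choose an integer $c\ge0$ with $s^cy\in\widehat\cO$. Fix an even $I$, and then a large $I_1$. Put $\lambda_i=\deg\omega_i-N_0<0$ and $\psi_i^{[N]}=\psi_i^{(N)}/(\lambda_i)_N$. For $N\ge I$ let $Y_N$ be the family
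$$\psi_i^{[N-a]},\qquad\psi_i^{[N-a-b-c]}g^{(b)}\qquad(0\le a<I,\ 0\le b\le I_1,\ g\text{ an entry of }y),$$
omitting members with a negative index. It lies in $W_{N_0+N}\cap\mathcal R_{j+1}$, and its image $\overline Y_N$ spans $\widehat\cO/s^I$. Apply Theorem \ref{gcd} and \eqref{super} to $Y_0\cup Y_I\cup Y_{2I}\cup\dots\cup Y_{lI}$, and let $l\to\infty$. We get
\begin{equation}\label{window}
\liminf_{N\to\infty}H(\overline Y_N)\le(j+1)\,h(y)\,I\deg E.
\end{equation}

For $\lambda>\lambda_i$, the rational numbers $(\lambda)_N/(\lambda_i)_N$ tend to $0$ in $\RR$. By \eqref{deriv}, the families $\overline Y_N$ lie in a fixed finite-dimensional $\QQ$-vector space, and they converge in its real topology. The limit $\overline Y_\infty$ consists of
$$s^a\omega_i\qquad\text{and}\qquad s^{a+c}\omega_i\sum_\lambda(\lambda)_b\,g_\lambda\pmod{s^I}.$$
The maximal minors converge in the same sense.

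For each place $p$ and each $\epsilon>0$, the set $\{g:|g|_p<\epsilon\}$ is a $\QQ$-subspace. It is therefore closed in every finite-dimensional $\QQ$-space. So for large $N$, each minor of $\overline Y_N$ is at least as large at $p$ as its limit. The minor formed by the $\psi_i^{[N-a]}$ is block triangular and independent of $N$, and it supplies an integrable lower bound. Fatou's lemma gives $H(\overline Y_\infty)\le\liminf H(\overline Y_N)$.

Since $I_1$ is large, the $\QQ$-span of $\overline Y_\infty$ contains every $s^{a+c}\omega_ig_\lambda$. Filter $\widehat\cO/s^I$ by powers of $s$. Each of the last $I/2$ quotients receives the family consisting of the $\omega_i$ and the $\omega_i\zeta_{g,\lambda}$ with $\lambda+c\le I/2$. By \eqref{super} and \eqref{window}, this family has Pl\"ucker height at most $2(j+1)h(y)\deg E$. This bound is independent of $I$. Monotone convergence gives $\int\log^+\sup_{a\in\mathcal C}|a|_p<\infty$.
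\end{proof}

\subsection{Further refinement}

\begin{lemma}\label{finite}
The $k$-span of $\mathcal C$ is finite-dimensional.
\end{lemma}

\begin{proof}
We verify the remaining hypotheses of Lemma \ref{northcott}. Let $q$ be a geometric point above $\Theta$, and put $e=e_q$ and $b=s^{1/e}$. The completion at $q$ is $\overline{L_0}((b))$. The homogeneous element with leading term $ab^i$, where $a\in\overline{L_0}$, is
\begin{equation}\label{homog}
b^i\sum_{l\ge0}(-s)^la^{(l)}/l!.
\end{equation}
Let $\mathcal C'$ be the set of leading coefficients of the $g_\lambda$, for all entries $g$ of $y$ and all $q$. The elements of $\mathcal C$ and of $\mathcal C'$ are linear combinations of one another, with a bounded number of terms and with coefficients from a fixed finite set.

We use the following observation. Let $A\subset\overline{L_0}$ be a $\partial$-stable $\QQ$-algebra, and let $\mathfrak a\subset\overline{L_0}$ be a $\partial$-stable $A$-module. Suppose that some uniformizer $t$ at $q$ satisfies
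\begin{equation}\label{chart}
t^{e-1}t'\in e^{-1}+tA[[t]],\qquad g\in\mathfrak a((t)).
\end{equation}
Solving $s'=1$ shows that $b\in t+t^2A[[t]]$, up to a root of unity. So $g\in\mathfrak a((b))$. By \eqref{homog}, the leading coefficients of all the $g_\lambda$ lie in $\mathfrak a$.

First take for $t$ a rational function with $(t^{e-1}t')(q)=1/e$. By Eisenstein's theorem on algebraic power series, \eqref{chart} holds with $\mathfrak a=A$ finite and \'etale over some $R[1/G]$. After enlarging $G$ we get $\mathcal C\subset R[1/G]$.

Now let $p\in P_\infty$ be a place with $w_p\ne0$ at which $\mathcal C$ is bounded. Extend the Gauss norm $|\cdot|_{w_p}$ to $\overline{L_0}$, with valuation ring $\cO$. By \eqref{homog} and Lemma \ref{units}(c), the elements of $V$ are Laurent series in $b$ with bounded coefficients. They are holomorphic on the punctured open unit disc over the completion of $\overline{L_0}$. We obtain an analytic map $\gamma$ from the open unit disc to the component of $\Sigma_{\overline{L_0}}$ through $q$. It is \'etale at $0$. Moreover $\gamma^{-1}(q)=\{0\}$, because $q$ is a pole of an element of $V$.

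The target has positive genus. So the image of $\gamma$ misses the minimal skeleton \cite[\S4.5]{Be}, and lies in the residue disc of $q$ on the stable model of the pointed curve. There $\gamma$ is a bounded power series with one simple zero. Hence it is an isomorphism onto a concentric disc. After a blow-up, this disc is the residue disc of a smooth point on a model over $\cO$.

Choose a local equation $t$ of the section $q$ on this model, with $t\in b+b^2\cO[[b]]$. Then \eqref{chart} holds for $A=\cO$ and $\mathfrak a=\mu\cO$, with a suitable $\mu\ne0$. The rational functions $t^{e-1}t'$ and $t^{ec}g/\mu$ are holomorphic and bounded by $1$ on the residue disc. So they are regular at its closed point. The model is of finite presentation, so their expansions in $t$ have coefficients in a finitely generated $k$-algebra $A_0\subset\cO$. Choose one $A_0$ for all $q$ and $g$.

Suppose that another Gauss norm $|\cdot|_w$ has an extension to $\overline{L_0}$ whose valuation ring $\cO'$ contains $A_0$. By Lemma \ref{units}(c), the observation applies to $\cO'$ and $\mu\cO'$. So $\mathcal C$ is bounded in $|\cdot|_w$. Algebraically closed valued fields admit quantifier elimination. Hence, for $w\neq0$, the existence of such an extension depends only on finitely many comparisons $|G_1|_w\le|G_2|_w$ with $G_1,G_2\in R$. These depend only on the signs of finitely many rational linear forms in $w$. The extension therefore exists on a relatively open rational polyhedral cone containing $w_p$. Thus $w_p$ is a nonnegative combination of rational points of this cone, and Lemma \ref{northcott} applies.
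\end{proof}

\subsection{Proof of Proposition \ref{malm}}
Fix $q\in\Theta$ and put $\Omega=k((s))\subset L_q$. By Lemma \ref{finite}, the $\zeta_{g,\lambda}$ span a finite-dimensional $k$-space. By \eqref{homog}, a $k$-linear relation among leading terms of homogeneous elements of one degree lifts to a relation over $k[[s]]$. So $V$ lies in the $\Omega$-span of finitely many homogeneous elements. In particular $\dim_\Omega\Omega V<\infty$.

Each homogeneous element has a power that is a power of $s$ times a constant of $L_q$. These constants form a copy of the residue field at $q$, which has transcendence degree $m$ over the copy of $k$ inside $\Omega$. Also $v$ is algebraically independent over $\Omega$, as one sees from terms of lowest order. Hence $\trdeg(\Omega L/\Omega)=m$, whereas $\trdeg(L/k)=m+1$.

For large $a$, the tuple $(y,y',\dots,y^{(a)})$ generates $L$ over $k$. Let $Z_a$ be a resolution of its projective closure over $k$, with generic point $\eta$ and hyperplane class $M$. This variety is geometrically integral of dimension $m+1$, and $M$ is nef. Since $\dim_kV=\infty$, the degree $M^{m+1}$ tends to infinity with $a$.

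Work in an algebraically closed field $\mathbb U\supset L_q$. Let $\Lambda\subset Z_a$ be the closure of $\eta$ over $\overline\Omega$. It is a prime divisor. Its degree $\delta=M^m\cdot\Lambda$ is independent of $a$ for large $a$, because $\Omega V$ is finite-dimensional. Its field of definition $k_1\supset k$ is also independent of $a$.

We claim that $k_1\subset L$. Otherwise some automorphism of $\mathbb U$ over $L$ carries $\Lambda$ to a divisor $\Lambda'\ne\Lambda$ of the same degree, which also contains $\eta$. This is impossible if $m=0$. If $m\ge1$, a component of $\Lambda\cap\Lambda'$ through $\eta$ gives $\Lambda\cdot\Lambda'\cdot M^{m-1}\ge1$. Neither divisor is defined over $\bar k$. So each is numerically equivalent to a distinct conjugate, and $\Lambda^2M^{m-1}\ge0$, $\Lambda'^2M^{m-1}\ge0$. The Hodge index theorem gives
$$2M^{m+1}\le\big((\Lambda+\Lambda')^2M^{m-1}\big)\,M^{m+1}\le4\delta^2.$$
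This fails for large $a$, and the claim follows.

Now $\trdeg(L/k_1)=m$, so $k_1$ is a function field of one variable over $k$. Choose $\phi\in k_1\setminus k$ and put $c_1=[k_1:k(\phi)]$. We may assume that $\phi$ is a morphism on $Z_a$. Its generic fibre consists of at most $c_1$ conjugates of $\Lambda$. So $\Phi=\phi^*\cO(1)$ satisfies $M^m\cdot\Phi\le c_1\delta$.

Let $N$ be any positive integer. By Siu's inequality \cite[Theorem 2.2.15]{La}, $M-N\Phi$ is big as soon as $M^{m+1}>(m+1)Nc_1\delta$, and this holds for large $a$. So for some $l\ge1$ there is $g\in L^*$ such that both $g$ and $g\phi^{Nl}$ represent sections of $lM$. Both then lie in $\mathcal R_l$. By (P1), $N\,h(1,\phi)\le h(y)$. Since $N$ is arbitrary, $\phi\in k$. This contradiction proves the proposition.\qed

\section{Proof of Theorems \ref{main} and \ref{ff}}

The last lemma is a form of a result of Andr\'e \cite{An} on solution algebras. For Picard--Vessiot theory see \cite{PS}.

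\begin{lemma}\label{pv}
Let $k'$ be a differential field with $k\subset k'\subset L$, and let $W\subset L$ be a finite-dimensional $\partial$-stable $k'$-space. After an extension of scalars, a geometric component of $\Spec k'[W]$ has a dense orbit under a connected linear algebraic group.
\end{lemma}

\begin{proof}
Replace $k'$ by its algebraic closure and $L$ by a compositum. Both have the same algebraically closed field of constants $k_c$. Let $A=k'[W]$, and let $k''$ be the Picard--Vessiot extension for $W$, with group $G$.

The domain $A\otimes k''$ is generated over $k''$ by constants. So it equals $A_0\otimes_{k_c}k''$, where $A_0$ is a finitely generated $k_c$-algebra with an algebraic action of $G$. A $G$-invariant element of $\operatorname{Frac}A_0$ is a constant of $\operatorname{Frac}(A\otimes k'')^G=\operatorname{Frac}A$. It therefore lies in $k_c$. By Rosenlicht's theorem, $G$ has a dense orbit on $\Spec A_0$, and so does its identity component.
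\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{ff}]
Suppose that one of them is false, and take $L$ and $\bfx$ from Proposition \ref{limit}. By Propositions \ref{first} and \ref{malm}, $\trdeg(L/L_0)\le1$ and $L_0V$ is finite-dimensional.

If $\trdeg(L/L_0)=1$, apply Lemma \ref{pv} to $k'=L_0$ and $W=L_0V$. It shows that a geometric component of $\Sigma$ is rational. But its genus is at least $2$.

So $L$ is finite over $L_0$. Choose a basis of $L_0V$ among the derivatives of the entries of $y$. Let $\mathcal C\subset L_0$ be the set of coordinates of all those derivatives in this basis. By Theorem \ref{gcd},
$$\int\log^+\sup_{a\in\mathcal C}|a|_p\le[L:L_0]\,h(y)<\infty.$$
The derivatives lie in a finite \'etale algebra over some $R[1/G]$, so $\mathcal C\subset R[1/G]$ after enlarging $G$. By Lemma \ref{units}(c), $\mathcal C$ is bounded in every Gauss norm. Lemma \ref{northcott} shows that $V$ is finite-dimensional over $k$.

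Apply Lemma \ref{pv} to $k'=k$ and $W=V$. The tuple $y$ defines a morphism $\Spec k[V]\to U$. It is nonconstant because $h(\bfx)=1$, and its image contains a point that is generic over $K$. A connected linear algebraic group is generated by subgroups isomorphic to $\mathbb G_a$ or $\mathbb G_m$. So, over an extension field, there is a nonconstant morphism $\mathbb G_m\to U$ through a point generic over $K$.

Spreading it out gives a dominant morphism $\mathbb G_m\times T\to U$ that is nonconstant on the general $\mathbb G_m$. We may cut $T$ down to dimension $n-1$. The logarithmic ramification formula then shows that $K_X+D_X$ has degree at most $0$ on the general curve of this family. This is impossible, because $K_X+D_X$ is ample.
\end{proof}

\section{Proof of Corollaries \ref{defect} and \ref{ggl}}

Theorem \ref{main} gives $\sum_id_i\big(1-\delta^{(1)}_{\bff}(D_i)\big)\ge1/C$, and each term of the sum is nonnegative. This proves Corollary \ref{defect}.

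For Corollary \ref{ggl}, take constants $C$ and $b$ that work in both theorems, and let $Z$ be the union of the two exceptional hypersurfaces. For a curve as in (a), the first main theorem gives
$$\sum_iN^{(1)}_{F_i(\bff)}(0,r)\le\frac{\deg D}{\ell}\,T_{\bff}(r)+{\rm O}(1).$$
This contradicts Theorem \ref{main} unless the curve lies in $Z$.

In (b), the set $S=x^{-1}(D)$ is not empty. If $2\mathsf g-2+|S|\le0$, then $\Gamma\setminus S$ is $\CC$ or $\CC^*$, and the image lies in $Z$ by (a). Otherwise $|S|+\mathsf g+1\le4(2\mathsf g-2+|S|)$, and Theorem \ref{ff} applies with $\operatorname{ht}F=0$.\qed

\end{document}
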